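\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}
\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}\def\bA{\mathbb{A}}\def\p{\mathbb{P}}
\def\O{\mathcal{O}}\def\sE{\mathcal{E}}\def\sK{\mathcal{K}}\def\sL{\mathcal{L}}
\def\sN{\mathcal{N}}\def\sR{\mathcal{R}}\def\sT{\mathcal{T}}\def\sW{\mathcal{W}}
\def\g{\mathfrak{g}}\def\n{\mathfrak{n}}\def\fK{\mathfrak{K}}\def\T{\mathsf{T}}
\def\l{\lambda}\def\ul{\underline{\lambda}}\def\e{\epsilon}
\def\Gr{\mathrm{Gr}}\def\tY{\tilde{Y}}\def\tT{\tilde{T}^*}
\def\cu{\mathrm{cup}}\def\ca{\mathrm{cap}}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Functorial tangle homology in all types]{Functorial minuscule tangle homology from the affine Grassmannian in all types}
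\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a simple Lie algebra, not necessarily simply-laced. We lift the Reshetikhin--Turaev invariants of tangles labelled by minuscule representations of $\g$ to a 2-functor. Tangles act on derived categories of coherent sheaves on convolution varieties, and cobordisms act by natural transformations, with no ambiguity of sign or scalar. The Reshetikhin--Turaev maps are recovered on integral Grothendieck groups. In types $B$ and $C$ the varieties of the Langlands dual group give the wrong answer, and we use those of a simply-laced group with an involution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Under geometric Satake, a tensor product $V_{\l_1}\otimes\dots\otimes V_{\l_n}$ of minuscule representations is the cohomology of a smooth projective convolution variety $Y(\ul)$. Cautis and Kamnitzer \cite{CK1,CK2} proposed to categorify the Reshetikhin--Turaev invariants by functors between the derived categories of these varieties. For $\mathfrak{sl}_m$, Cautis, Kamnitzer and Licata \cite{CKL} used a categorical skew Howe duality to construct the equivalence
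$$D(Y(\l,\mu))\xrightarrow{\sim}D(Y(\mu,\l))$$
which lifts the R-matrix. Cautis \cite{C2} extended this to all type $A$ tangles.

We construct this equivalence for all minuscule representations of all simple Lie algebras and extend it to tangles and to their cobordisms (Theorem \ref{thm:main}). In particular the resulting link homologies are functors on the category of link cobordisms. To our knowledge such functoriality was known only for theories built from type $A$.

The closest work in other types is Webster's. He categorified the tangle invariants algebraically for every $\g$, leaving functoriality as a conjecture \cite{W1}. Following Aganagi\'c \cite{Ag}, he also realized the simply-laced minuscule case by coherent sheaves on resolved transverse slices \cite{W2}. We do not compare our homologies with his, and we do not treat non-minuscule labels.

\subsection{The crossing}
The Beilinson--Drinfeld deformations of $Y(\l,\mu)$ and $Y(\mu,\l)$ are birational. Up to a line bundle, our kernel is a square root of the canonical sheaf of the graph. This generalizes Cautis' description of the type $A$ kernel \cite{C1}, from which we also take the idea of proving that a kernel is Cohen--Macaulay by looking at its adjoint. Locally the kernel is the pushforward of a logarithmic Koszul complex. This is suggested by the description through Hodge modules which Cautis, Dodd and Kamnitzer \cite{CDK} proved for Grassmannians and expected for cominuscule varieties. Invertibility and the braid relation then come from a single vanishing theorem, and no Howe dual is needed.

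\subsection{Folding}
The original proposal fails in types $B$ and $C$ (Remark \ref{rem:nogo}). We repair it by folding, in the manner of Lusztig \cite{Lu}. Folding was proposed for knot homology in \cite{Ag}. Bodish, Elias and Rose \cite{BER} applied it to Khovanov--Rozansky homology in the case of the spin representation.

\subsection{Cobordisms}
Invariance up to scalars follows from a rigidity argument going back to Khovanov \cite{Kh}. In type $A$ the scalars were removed in \cite{CMW,Bl,ETW}, the last two using a semisimple deformation of Lee type. Here that role is played by matrix factorizations of a moment map.

\subsection{Organization}
Section \ref{sec:setup} defines the varieties and functors, and section \ref{sec:main} states the results. Section \ref{sec:cob} deduces functoriality from the tangle relations. These relations are proved in section \ref{sec:rel}, using local calculations from section \ref{sec:prems}. Section \ref{sec:K} treats Grothendieck groups.

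\section{Geometric setup}\label{sec:setup}

\subsection{Notation}
Let $G$ be a simply-laced simple adjoint group over $\C$, with maximal torus $T$ and Coxeter number $h$. We identify roots with coroots, so that $(\alpha,\alpha)=2$. We consider two cases:
\begin{itemize}
\item $\g=\operatorname{Lie}G$ and $\sigma=1$;
\item $(G,\g)$ has type $(A_{2n-1},B_n)$ or $(D_{n+1},C_n)$, and $\sigma$ is the pinned involution of $G$.
\end{itemize}
Every simple $\g$ with a nontrivial minuscule representation occurs. The weights of $\g$ are the $\sigma$-invariant coweights of $G$, and its simple roots are the sums over $\sigma$-orbits of simple roots. Its minuscule weights $\l$ are the $\sigma$-invariant minuscule coweights. The weights of $V_\l$ are the $\sigma$-invariant Weyl conjugates of $\l$. Put $\l^*=-w_0\l$.

The group $\C^\times$ acts by loop rotation. We pass to a fixed, sufficiently divisible cover and write its representation ring as $\sR=\Z[q^{\pm1/N}]$, where the coordinate on $\bA^1$ has character $t=q^2$. Let $D(Y)$ be the bounded derived category of $\C^\times\times\langle\sigma\rangle$-equivariant coherent sheaves. A \emph{twist} is the tensor product with a character of this group, and $\simeq$ means isomorphic up to twist. All functors are derived. We write $K(Y)$ for the Grothendieck group of $D(Y)$, taken modulo the induced objects $\mathcal F\oplus\sigma^*\mathcal F$ when $\sigma\neq1$.

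\subsection{The varieties}
Let $\Gr=G((z))/G[[z]]$, with base point $o$ and $T$-fixed points $z^\mu$. For minuscule $\l_1,\dots,\l_n$ put
$$Y(\ul)=\{o=L_0\xrightarrow{\l_1}L_1\xrightarrow{\l_2}\cdots\xrightarrow{\l_n}L_n\},$$
where arrows denote relative positions. It maps to $\Gr$ by $L_n$. Write $\Gr_\l=Y(\l)$ and $d_\l=\dim\Gr_\l$.

We also use configurations indexed by other connected graphs. Fixing one vertex gives a projective scheme, which is smooth for a tree. All sheaves constructed on configurations will be equivariant for the loop group of the simply connected cover of $G$. This group is transitive on each component of $\Gr$, so it does not matter which vertex is fixed.

The ample generator of $\operatorname{Pic}\Gr_\l$ gives a line bundle $\sE(L,L')$ for each edge $L\xrightarrow{\l}L'$. Its $h$th power is the anticanonical bundle in the direction of $L'$, and this fixes the action of $\C^\times$. The points fixed by both $T$ and $\sigma$ lie in one component of the $\sigma$-fixed locus, and we let $\sigma$ act trivially on the fibres there. We have $\sE(L',L)\simeq\sE(L,L')^{-1}$, since the two relative tangent spaces have opposite $T$-weights.

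By a \emph{kernel} we mean an equivariant complex on the derived fibre product $Y(\ul)\times_\Gr Y(\underline\mu)$. Its pushforward to the product is a Fourier--Mukai kernel. Kernels can be composed and, letting $L_0$ vary, placed side by side. By base change, two kernels placed side by side commute, naturally in both. Call the resulting 2-category $\fK$. A kernel whose pushforward is a sheaf is determined by that equivariant sheaf, so the derived structure will matter only in section \ref{sec:cob}.

\subsection{The deformations}
Let $\tY(\ul)\to\bA^n$ be the Beilinson--Drinfeld family. Here the $L_i$ are $G$-bundles on $\bA^1$, and $L_i$ is a modification of $L_{i-1}$ of type $\l_i$ at the point $x_i$. This is an iterated flag bundle, and the $\sE$ extend to it uniquely.

Modifications at distinct points commute. So over $x_1\neq x_2$ there is an isomorphism $\tY(\l,\mu)\cong\tY(\mu,\l)$, where $\l$ stays attached to $x_1$. Let $\Gamma$ be the normalized closure of its graph. It carries a family of quadrilaterals
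$$A\xrightarrow{\l}B\xrightarrow{\mu}C,\qquad A\xrightarrow{\mu}B'\xrightarrow{\l}C.$$
Write $|AC|$ for the length of the relative position of $A$ and $C$. We will see in Proposition \ref{prop:quad} that the prime divisors over $x_1=x_2$ can be numbered $Z_0,\dots,Z_r$ so that $|AC|^2=|\l+\mu|^2-2j$ at the generic point of $Z_j$. Define $\delta_j$ by $K_{\Gamma/\tY(\l,\mu)}=\sum\delta_jZ_j$.

Let $\gamma$ be the highest root. The roots $\alpha$ with $(\alpha,\gamma)=1$ form $h-2$ pairs $\{\alpha,\gamma-\alpha\}$. A minuscule $\l$ takes the value $1$ on exactly one root of each pair. Choose a root from each pair once and for all, and let $\e_\l$ count the chosen roots with $(\alpha,\l)=1$.

\subsection{The functors}
For $p\equiv\e_\l+\e_\mu+1\pmod 2$ define the reflexive sheaf
$$\tilde\sT^p_{\l\mu}=\O_\Gamma\Big(\sum_j\frac{\delta_j+pj}{2}\,Z_j\Big).$$
Push it forward to $\tY(\l,\mu)\times_{\bA^2}\tY(\mu,\l)$. It is flat over $\bA^2$, and we write $\sT^p_{\l\mu}$ for its fibre over $0$. The \emph{crossings} are
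$$\T^\pm_{\l\mu}=\sT^{\,\e_\l-\e_\mu\pm1}_{\l\mu}.$$
Put $a_\l=(\e_\l-\e_{\l^*}-h)/2$. The kernels $\cu_\l:\emptyset\to(\l,\l^*)$ and $\ca_\l:(\l,\l^*)\to\emptyset$ are the line bundles $\sE(L_0,L_1)^{a_\l}$ and $\sE(L_0,L_1)^{a_{\l^*}}$ on $\{L_0=L_2\}\cong\Gr_\l$. Proposition \ref{prop:quad} shows that all the coefficients and exponents here are integers.

Consider a diagram $\tau$ of an oriented tangle with minuscule labels. A downward strand labelled $\l$ is read as $\l^*$. Composing cups, caps and crossings gives a kernel $\Psi(\tau)$.

\section{The main theorem}\label{sec:main}

\begin{Theorem}\label{thm:rel}
The following relations hold in $\fK$.
\begin{enumerate}
\item $\T^+_{\l\mu}$ and $\T^-_{\mu\l}$ are mutually inverse.
\item $\T^+_1\T^+_2\T^+_1\cong\T^+_2\T^+_1\T^+_2$ on three strands with any labels.
\item A zigzag formed by a cup and a cap is the identity up to twist.
\item Rotating $\T^\pm_{\l\mu}$ with a cup and a cap gives $\T^\mp_{\mu^*\l}$ up to twist.
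\item $\T^\pm_{\l\l^*}\circ\cu_\l\simeq\cu_{\l^*}[\mp d_\l]$.
\end{enumerate}
\end{Theorem}

Let $\psi$ be the Reshetikhin--Turaev functor of $U_q(\g)$ over $\sR$. We use the ribbon structure of \cite{ST}, in which the unknot has value $(-1)^{\langle2\rho^\vee,\l\rangle}\dim_qV_\l$. It changes the usual invariant of a tangle by a sign.

\begin{Theorem}\label{thm:main}
Let $\g$ be any simple Lie algebra with a nontrivial minuscule representation. The oriented cups, caps and crossings can be twisted so that the following hold.
\begin{enumerate}
\item The isomorphism class of $\Psi(\tau)$ is an invariant of the framed tangle $\tau$.
\item There are isomorphisms of $\sR$-modules $K(Y(\ul))\cong V_{\l_1}\otimes\dots\otimes V_{\l_n}$ which carry $[\Psi(\tau)]$ to $\psi(\tau)$ for all $\tau$ simultaneously.
\item After shifting the kernel of each elementary diagram by $[0]$ or $[1]$, $\Psi$ extends to a 2-functor on oriented labelled tangle cobordisms. Thus a cobordism gives a homogeneous morphism of kernels, of even cohomological degree, which depends only on its isotopy class relative to the boundary. These morphisms respect composition of cobordisms and of tangles.
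\end{enumerate}
\end{Theorem}

\begin{Corollary}
There is a functor from links in $\mathbb R^3$ with minuscule labels, and cobordisms in $\mathbb R^3\times[0,1]$, to finite-dimensional bigraded representations of $\langle\sigma\rangle$ and homogeneous maps. The graded supertrace of $\sigma$ is the Reshetikhin--Turaev invariant for $\g$.
\end{Corollary}

\begin{Remark}\label{rem:nogo}
Suppose that $\g$ has type $B$ or $C$ and that we use the affine Grassmannian of its Langlands dual, with cups and caps given by any shifted equivariant line bundles on $\{L_0=L_2\}$. Let $d$ be the dimension of this locus. Its conormal bundle has rank $d$ and weight $t$. So the value of the circle is a monomial times a polynomial in $t$ of degree at most $d$.

On the other hand, the two top exponents of $\dim_qV_\l$ differ by $(\alpha,\alpha)$ for a short root $\alpha$. The extreme exponents differ by a sum of $d$ terms $(\alpha_i,\alpha_i)$, some with $\alpha_i$ long. Hence no rescaling of $q$ makes the two values agree.
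\end{Remark}

\section{Cobordisms}\label{sec:cob}

In this section we deduce Theorem \ref{thm:main}(iii) from Theorem \ref{thm:rel}. We forget the action of $\C^\times\times\langle\sigma\rangle$. Each elementary morphism will span a one-dimensional $\Hom$ space, so it is automatically homogeneous.

\subsection{Movies}
An elementary diagram has one cup, cap or crossing and any number of vertical strands. A cobordism is presented by a movie, each step of which changes a diagram in a horizontal strip. The \emph{isotopy steps} are the Reidemeister moves, zigzags, passages of a crossing through a cup or cap, and exchanges of height. The \emph{Morse steps} are births, deaths and saddles.

By \cite{CRS} (see \cite{Kh} for tangles), movies of isotopic cobordisms are related by reordering steps in disjoint strips and by a finite list of local moves, with vertical strands added on both sides. We use two features of that list.
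\begin{enumerate}
\item[(M1)] In a local move the surface is a union of discs whose boundary is an unlink.
\item[(M2)] Each side has at most one Morse step, except in the crossingless moves which cancel a saddle against a birth or death.
\end{enumerate}

The normal bundle of $\{L_0=L_2\}$ is its cotangent bundle (section \ref{se:slices}), and $a_\l+a_{\l^*}=-h$. So by Grothendieck duality, which is linear over $\Gr$, the right and left adjoints of $\cu_\l$ in $\fK$ are $\ca_\l[-d_\l]$ and $\ca_\l[d_\l]$. The units and counits give morphisms for the Morse steps. Births and deaths have cohomological degree $-d_\l$, and saddles have degree $d_\l$.

Theorem \ref{thm:rel} gives isomorphisms for the isotopy steps. These have degree $0$, except that a Reidemeister I move has degree $d_\l$ times the change in writhe. The degree of a movie is the sum of the degrees of its steps.

\begin{Lemma}\label{lem:rigid}
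If a movie $\Sigma$ from $\tau$ to $\tau'$ satisfies (M1), then
$$\dim\Hom_\fK(\Psi(\tau),\Psi(\tau')[\deg\Sigma])\le1.$$
\end{Lemma}
\begin{proof}
Bend all lower endpoints up to the right. By Theorem \ref{thm:rel}(iii) this operation can be undone, so it is injective on morphisms. Thus we may assume that there are no lower endpoints.

Let $\bar\tau$ be the reflection of $\tau$ in a horizontal plane. There is a movie from $\emptyset$ to $\bar\tau\tau$ with a birth for each cup of $\tau$, a saddle for each cap and a Reidemeister II move for each crossing. If $k$ is its degree, the right adjoint of $\Psi(\tau)$ is $\Psi(\bar\tau)[k]$. Follow this movie by $\Sigma$, and then by an isotopy from the unlink $\bar\tau\tau'$ to a vertical stack $O$ of circles, with labels $\mu_i$ say. Our space becomes $\Hom(\Psi(\emptyset),\Psi(O)[k'])$, where $k'$ is the degree of the whole movie.

Its surface is a union of discs. Its Reidemeister I contributions cancel, since for each label the writhe of that sublink starts and ends at zero. So $k'=-\sum d_{\mu_i}$.

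A circle labelled $\mu$ gives $\bigoplus_iH^*(\Gr_\mu,\Lambda^iT\otimes\omega)[i]=H^*(\Gr_\mu,\C)[d_\mu]$. Hence the lowest cohomology of $\Psi(O)$ is one-dimensional and lies in degree $k'$. Both kernels live on a derived scheme with one point, and $\Psi(\emptyset)$ is its residue field. The claim follows by truncation.
\end{proof}

\subsection{Localization}
The $T$-fixed points of $Y(\ul)$ are indexed by sequences $(\mu_1,\dots,\mu_n)$ of Weyl conjugates of the $\l_i$, with $L_i=z^{\mu_1+\dots+\mu_i}$. All their tangent weights are roots. A horizontal section of an oriented diagram has a \emph{marked} fixed point: an upward strand labelled $\l$ gets weight $\l$, and a downward one gets $-\l$. The total weight $\mu$ of the marked point is the same at all heights and throughout a movie, so we fix it.

Let $G_1[z^{-1}]$ be the kernel of evaluation at $\infty$, and let $\sW=G_1[z^{-1}]z^\mu$. This is a transverse slice to the $G[[z]]$-orbits, so its derived preimage $\sW(\ul)\subset Y(\ul)$ is a smooth variety. Fix a generic $\xi\in\operatorname{Lie}T$. Define a function on $\sW$ by
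$$w(gz^\mu)=(\xi,g_1),\qquad g=1+g_1z^{-1}+\cdots.$$
The variety $\sW(\ul)$ is symplectic, and $w$ is a Hamiltonian for the action of $\xi$ \cite[Section 2]{KWWY}. So the critical points of $w$ on $\sW(\ul)$ are the fixed points of total weight $\mu$, and they are nondegenerate.

Restrict our kernels to $\sW$, and push them forward to the fibre products over $\bA^1$ defined by $w$. Such kernels act on the idempotent-complete categories of matrix factorizations of $w$, compatibly with composition and with morphisms \cite{Pr}. By Kn\"orrer periodicity, each of these categories is a sum of copies of the category of $\Z/2$-graded vector spaces, one for each critical point. So a diagram $\tau$ gives a matrix $\Phi(\tau)$ of $\Z/2$-graded vector spaces. An entry vanishes unless its pair of fixed points lies in the support of the kernel.

\begin{Lemma}\label{lem:lee}
For an elementary diagram, every entry of $\Phi$ has dimension at most one. The entry between the marked points has dimension one.
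\end{Lemma}
\begin{proof}
A cup is given by a correspondence which is a $\Gr_\l$-bundle over the source and has codimension $d_\l$ in the target. Work near a fixed point of the correspondence. Let $u_1,\dots,u_{d_\l}$ be its equations, and extend coordinates $x$ from the source. The potential on the target is $w(x)+\sum u_iv_i$ for some functions $v_i$. Nondegeneracy forces $(x,u,v)$ to be coordinates. So this entry of the cup is Kn\"orrer's equivalence. The statement for caps follows by adjunction.

A crossing is invertible, so it gives a permutation matrix of lines. If both strands point up, the weights $(\l,\l')$ can only go to $(\l',\l)$, since their sum and all other weights are preserved. Any other crossing is a rotation of an upward one. Its marked entry therefore contains a product of nonzero marked entries.
\end{proof}

\subsection{Normalization}
\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
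Shift each elementary kernel so that its marked entry is even, and choose a basis vector of that entry. For any diagram, $\Phi(\tau)$ is a sum of lines indexed by \emph{states}, meaning choices of a fixed point at each level which are joined by nonzero entries. The line of the marked state has a basis vector. So a morphism of kernels has a \emph{marked coefficient}, from the marked state to the marked state. This coefficient is unchanged by composing with diagrams above and below.

Consider an isotopy step within its strip. By Lemma \ref{lem:lee} and the supports of cups and caps, one of its two sides has entries of dimension at most one. The sides are isomorphic, so this holds for both. Hence, also within a larger diagram, the step maps lines of states bijectively to lines of states and preserves the marked one. A Morse step also has nonzero marked coefficient, because that coefficient is a unit or counit of Kn\"orrer's equivalence.

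It follows that all steps now have even degree, so steps in disjoint strips commute. Rescale each step so that its marked coefficient is $1$.

Both sides of a local move then have marked coefficient $1$. With at most one Morse step, this is because isotopy steps do not mix states. In a cancellation move the diagrams are crossingless, so states are colourings of their components by weights. The steps only connect colourings which extend over the surface. Each component of the surface meets the boundary, so only marked states contribute.

By Lemma \ref{lem:rigid} the two sides are proportional. Hence they are equal.
\end{proof}

\section{Preliminaries}\label{sec:prems}

\subsection{Two general facts}
\begin{Lemma}\label{lem:CM}
Let $\sK$ be a bounded coherent complex on a smooth variety, with support of codimension at least $c$. If $\sK$ and $\sK^\vee[c]$ lie in $D^{\le0}$, then $\sK$ is a Cohen--Macaulay sheaf of codimension $c$.
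\end{Lemma}
\begin{proof}
The dual of an object of $D^{\le0}$ with such support lies in $D^{\ge c}$. So both complexes are sheaves.
\end{proof}

We use the following form of the Esnault--Viehweg vanishing theorem.

\begin{Theorem}[{\cite[Section 2.1]{AMPW}}]\label{thm:EV}
Let $g:\hat X\to W$ be projective, with $\hat X$ smooth, and let $E=\sum E_j$ have simple normal crossings. Let $\mathcal M$ be a line bundle such that $\mathcal M+\sum b_jE_j$ is $g$-ample for some $0<b_j<1$. Then $R^kg_*(\Omega^i(\log E)\otimes\mathcal M)=0$ for $i+k>\dim\hat X$.
\end{Theorem}

\subsection{Logarithmic Koszul complexes}
Let $X$ be smooth and projective of dimension $n$. Let $H$ be an effective divisor with complement $U$. Choose a projective log resolution $\rho:\hat X\to X$ which is an isomorphism over $U$, and put $E=(\rho^*H)_{\mathrm{red}}$. When a group acts, we take $\rho$ equivariant.

Let $\tT X\to X$ be the vector bundle of pairs $(\nabla,s)$, where $\nabla$ is an $s$-connection on $\O(H)$ at a point. Its fibre over $s=0$ is $T^*X$, and its canonical bundle is trivial. Let $\nabla_H$ be the meromorphic connection for which the canonical section is flat. Put $\Gamma^\circ=\{(s\nabla_H,s):s\ne0\}\cong U\times\C^\times$.

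On $\hat X\times_X\tT X$ we have the logarithmic form $\rho^*(\nabla-s\nabla_H)$. For irrational $\theta$, consider its Koszul complex, with
$$\Omega^i_{\hat X}(\log E)\otimes\O(\lfloor\theta\rho^*H\rfloor)\otimes\omega_X^{-1}\quad\text{in degree }i-n.$$
Let $\sK^\theta$ be its pushforward to $\tT X$.

\begin{Lemma}\label{lem:kos}
The complex $\sK^\theta$ is a Cohen--Macaulay sheaf without $s$-torsion, equal to $\O_{\Gamma^\circ}$ over $s\ne0$. We have $(\sK^\theta)^\vee[n]=\sK^{-\theta}\otimes\omega_X$. If the support of $H$ has simple normal crossings, then $\sK^\theta$ is unchanged on replacing $\hat X$ by $X$.
\end{Lemma}
\begin{proof}
The duality follows from Grothendieck duality, the wedge pairing, and $\lfloor\theta\rho^*H\rfloor+\lfloor-\theta\rho^*H\rfloor=-E$.

The fractional part of $\theta\rho^*H$ has all its coefficients in $(0,1)$. Subtracting a small exceptional divisor makes $\theta\rho^*H$ relatively ample. So Theorem \ref{thm:EV} gives $\sK^{\pm\theta}\in D^{\le0}$.

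For $s\neq0$ the form has a nonzero residue along each $E_j$, so its zero scheme is $\Gamma^\circ$. For $s=0$ it vanishes at a point of a stratum of $(\hat X,E)$ only if the covector kills the tangent space of that stratum. Such covectors form an isotropic subset of $T^*X$, of dimension at most $n$. Now Lemma \ref{lem:CM} gives the first claim.

In the normal crossing case, pulling back forms includes the sheaf built from $X$ into the one built from $\hat X$. Dualizing this inclusion for $-\theta$ gives the opposite inclusion.
\end{proof}

Suppose that a torus acts, with an isolated fixed point $u\in X$. Let $\C^\times$ scale $\tT X$ so that $s$ has character $t$. Write $[\,\cdot\,]_u$ for the character of the derived fibre at $(u,0)$, and put $\Lambda(V)=\sum(-1)^i\Lambda^iV$. Define $\chi^\theta_u$ by
\begin{equation}\label{eq:chi}
[\sK^\theta]_u=(-q)^n\,\omega_{X,u}^{-1}\,\O(H)_u^{\theta}\,\Lambda(T^*_uX)\,\chi_u^\theta .
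\end{equation}
This is a localized twisted motivic Chern class, and the next argument follows \cite{KW}. A \emph{limit along} a cocharacter $\eta$ means that we substitute $e^\beta\mapsto a^{(\beta,\eta)}e^\beta$ and let $a\to\infty$.

\begin{Lemma}\label{lem:limit}
Let $X^\eta$ be the fixed component through $u$. Let $n_+$ and $n_-$ count the positive and negative weights of $\eta$ on $T_u^*X$. If $X^\eta\subset H$, then $\chi_u^\theta$ tends to $0$ along $\eta$. Otherwise it tends to $q^{n_--n_+}$ times the class $\chi^\theta_u$ of $(X^\eta,H|_{X^\eta})$. The same holds equivariantly for an involution which fixes $u$ and commutes with the torus.
\end{Lemma}
\begin{proof}
Apply the localization theorem to $\rho$. A fixed component $Q\subset\hat X$ contributes through the class
$$\frac{\sum_i(-1)^iq^{n-2i}\,\Omega^i(\log E)\otimes\O(-\sum b_jE_j)}{\Lambda(N_Q^*)},$$
where $\sum b_jE_j$ is the fractional part of $\theta\rho^*H$. Let $k_j$ be the weight of $\O(-E_j)$ on $Q$. It is nonzero exactly when $Q\subset E_j$. The weights of $\Omega^1(\log E)$ are those of $\Omega^1$ with these $k_j$ replaced by $0$. So the contribution has order at most $\sum_j(b_jk_j-\max(k_j,0))$ in $a$. This is negative if $Q\subset E$.

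The only other component over $X^\eta$ is the closure of $U\cap X^\eta$, which is a log resolution of $X^\eta$. Its conormal directions contribute factors $(q-q^{-1}v)/(1-v)$. These tend to $q$ as $v\to0$ and to $q^{-1}$ as $v\to\infty$.
\end{proof}

\subsection{Cominuscule flag varieties}\label{se:comin}
Let $M$ be a simply-laced reductive group. Let $P$ be a maximal parabolic with abelian nilradical $\n$, and put $F=M/P$ and $F'=M/P^-$. Write $\omega_F=\O(-h_F)$. Take $X=F\times F'$, and let $H\in|\O(1,1)|$ be the complement of the open orbit. Then
$$\tT X=\tT F\times_{\bA^1}\tT F',\qquad\tT F=M\times^P(\n\times\bA^1),$$
where $\exp(v)\cdot(\xi,s)=(\xi+sv,s)$ for $v\in\n$. The variety $\Gamma^\circ$ is the graph of an isomorphism which sends $(1,\xi,s)$ to a point over $\exp(\xi/s)P^-$. Let $\Gamma_F$ be its normalized closure. The two moment maps add up to zero on $\Gamma^\circ$. So the closure may equally be taken in $\tT F\times F'$, and its special fibre lies in the union of the conormal bundles of the $M$-orbits in $X$.

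Let $\gamma_1,\dots,\gamma_r$ be a maximal set of orthogonal roots of $\n$. We call $r=r_F$ the rank. By \cite{RRS}, the Levi orbits in $\n$ and the $M$-orbits in $X$ have representatives
$$\xi_k=e_{\gamma_1}+\dots+e_{\gamma_k},\qquad u_k=(P,s_{\gamma_1}\cdots s_{\gamma_k}P^-)\qquad(0\le k\le r),$$
and the orbit of $\xi_r$ is open. Let $N_k$ be the closure of the conormal bundle of $Mu_k$.

A calculation in $SL_2^k$ shows that the curve $s\mapsto(1,\xi_k,s)$ in $\Gamma^\circ$ tends to the conormal vector $\zeta_k=(u_k,\xi_k)$. It also shows that $H$ has order $k$ along this curve. The conormal space at $u_k$ is the $2$-eigenspace of $\gamma_1+\dots+\gamma_k$ in $\n$. By $\mathfrak{sl}_2$ theory, the orbit of $\zeta_k$ is therefore open in $N_k$. So the moment map of $T^*X$ has rank $\dim X$ at $\zeta_k$, and the closure of $\Gamma^\circ$ is smooth over $\bA^1$ there.

Thus the special fibre of $\Gamma_F$ is $\sum N_k$, the pullback of $H$ is $\sum kN_k$, and $N_r$ is birational to $T^*F$. Write $K_{\Gamma_F/X\times\bA^1}=\sum c_kN_k$. The map $(v,s)\mapsto(sv,s)$ has Jacobian $s^{\dim F}$, and the invariant volume form on $U$ has a pole of order $h_F$ along $H$. Hence
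\begin{equation}\label{eq:disc}
K_{\Gamma_F/\tT F}=\sum_k(\dim F+c_k-h_Fk)N_k.
\end{equation}

\begin{Proposition}\label{prop:mult}
We have $\sK^\theta=\O_{\Gamma_F}(\sum m_kN_k)$ with $m_k=\frac12c_k+k(\lceil\theta\rceil-\frac12)$. In particular $c_k\equiv k\pmod2$.
\end{Proposition}
\begin{proof}
By Lemma \ref{lem:kos}, $\sK^\theta$ has this form for some integers $m_k(\theta)$, and $m_k(\theta)+m_k(-\theta)=c_k$. It remains to show that $m_k(\theta)-k\lfloor\theta\rfloor$ is independent of $\theta$.

Near $u_k$, the variety $X$ is torus-equivariantly the product of the orbit and a linear slice $J$. Accordingly $\sK^\theta$ is the product of the structure sheaf of the zero section over the orbit with a sheaf $\sK_J^\theta$ on the vector space $\tT J$.

The only roots in the span of $\gamma_1,\dots,\gamma_k$ are the $\pm\gamma_i$. Indeed, any other could be reflected to half the sum of four $\gamma_i$, which is impossible since $\n$ is abelian. Let $\eta$ be generic among the cocharacters orthogonal to $\gamma_1,\dots,\gamma_k$. Then $X^\eta=(\p^1\times\p^1)^k$, and $H$ restricts to the sum of the diagonals. By Lemmas \ref{lem:limit} and \ref{lem:kos}, the leading coefficient of $[\sK_J^\theta]_0$ along $\eta$ is
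$$(1-t)^k\prod_{i=1}^kv_i^{-\lfloor\theta\rfloor}$$
times a signed monomial independent of $\theta$. Here the $v_i$ are the characters of the coordinates on $J^\eta$.

Restrict to the subgroup $v_1=\dots=v_k=t$, which contains $\eta$ and fixes $\zeta_k$. On it $[\sK^\theta_J]_0=[\sK^\theta_J]_{\zeta_k}$. The latter is $t^{-m_k(\theta)}$ times a class independent of $\theta$. Comparing leading coefficients finishes the proof.
\end{proof}

\subsection{Slices}\label{se:slices}
Let $\nu_1,\dots,\nu_m$ be Weyl conjugates of minuscule coweights, all dominant if $m>2$. Let $\n=\n(\nu_1,\dots,\nu_m)$ be the sum of the root spaces with $(\alpha,\nu_i)=1$ for all $i$. Take the Levi subgroup of $G$ on whose roots all the $\nu_i$ agree, and let $M$ be its conjugate by $z^{\nu_1}$. It fixes every $z^{\nu_i}$. The stabilizer of $o$ in $M$ is a parabolic $P$ with nilradical $z\n$. Put $F(\nu_1,\dots,\nu_m)=M/P$.

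When $m=2$, we can conjugate so that $\nu_1$ is dominant and $\nu_2$ is dominant for the centralizer of $\nu_1$. Then in all cases each root of $\n$ is joined to $\gamma$ by adding simple roots without leaving $\n$. So $M/P$ is a point or is as in section \ref{se:comin}.

For dominant $\nu_i$, its index $h(\nu_1,\dots,\nu_m)$ is the sum of $(\alpha,\gamma)$ over the roots of $\n$. This is $2$ plus the number of pairs $\{\alpha,\gamma-\alpha\}$ on which all the $\nu_i$ agree. Therefore
\begin{gather}
h(\nu_1,\nu_2)\equiv h+\e_{\nu_1}+\e_{\nu_2}\pmod2,\label{eq:par}\\
h(\nu_1,\nu_2)+h(\nu_2,\nu_3)+h(\nu_3,\nu_1)=2h(\nu_1,\nu_2,\nu_3)+h.\label{eq:ind}
\end{gather}

Now let $\nu_1,\nu_2$ be conjugate to $\l^*,\mu$, and let $F=F(\nu_1,\nu_2)$. By translation we may assume $(x_1,x_2)=(0,s)$. The \emph{slice} is the family of paths over $\tT F$ given by
\begin{equation}\label{eq:slice}
(g,\xi,s)\mapsto(A,B,C)=\big(z^{\nu_1},\ g\,o,\ g\exp(\xi)(z-s)^{\nu_2}o\big).
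\end{equation}
The normal space to the orbit of the path $(z^{\nu_1},o,z^{\nu_2})$ is the cokernel of $\operatorname{Lie}G\to\n(\nu_1)\oplus\n(\nu_2)$, which is $\n$. So the slice is transverse to the orbits along $F$, and hence everywhere by loop rotation. For dominant $\nu_i$ it meets the unique closed orbit in $Y(\l,\mu)$, so it meets all orbits.

If $\xi=0$ and $s\ne0$, the fourth vertex is $B'=gz^{\nu_1}(z-s)^{\nu_2}o$, which is the point $gP^-$ of $F'$. Hence $\Gamma$ restricts to $\Gamma_F$ on the slice.

\begin{Proposition}\label{prop:quad}
\begin{enumerate}
\item The divisors $Z_j$ are as described in section \ref{sec:setup}. We have $\delta_j\equiv j(\e_\l+\e_\mu+1)\pmod2$ and $a_\l\in\Z$.
\item The sheaf $\sL=\O(\sum jZ_j)$ satisfies
$$\sL\simeq\sE(B,C)\sE(A,B')^{-1}\simeq\sE(B',C)\sE(A,B)^{-1}.$$
\item On a slice, $\sL=s^{-r_F}\O(-H)$. If $|\theta+\frac12(p+h_F)|<\frac12$, then $\tilde\sT^p=s^{-(\dim F+pr_F)/2}\sK^\theta$. In particular $\tilde\sT^p$ is Cohen--Macaulay.
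\item Viewed as a kernel from paths $(B',A,B)$ to paths $(B',C,B)$, the sheaf $\tilde\sT^p_{\l\mu}$ is $\tilde\sT^{-h-p}_{\mu^*\l}$ up to twist.
\item The right adjoint of $\tilde\sT^p_{\l\mu}$ is $\tilde\sT^{-p}_{\mu\l}$.
\end{enumerate}
\end{Proposition}
\begin{proof}
At $\zeta_k$ the relative positions of $(A,C)$ and $(B,B')$ are conjugate to
$$\nu_2-\nu_1+\gamma_1+\dots+\gamma_k\quad\text{and}\quad\nu_1+\nu_2-\gamma_1-\dots-\gamma_k .$$
So raising $k$ by one raises $|AC|^2$ by $2$ and lowers $|BB'|^2$ by $2$. This gives the numbering, with $Z_j$ restricting to $N_{r_F-j}$. It also shows that using the other diagonal reverses the numbering. By (\ref{eq:disc}) and Proposition \ref{prop:mult} we get $\delta_j\equiv j(h_F+1)$. The same two results give (iii) whenever $p\equiv\delta_1$.

Over $x_1\ne x_2$ the bundles $\sE(B,C)$ and $\sE(A,B')$ agree, so their ratio has the form $\O(\sum b_jZ_j)$. On the dominant slice this ratio is $\O(-1,-1)$. The only units on $U\times\C^\times$ are monomials in $s$, so $b_j-j$ is constant. Together with the symmetric statement, this is (ii).

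Taking $h$th powers in (ii) shows that the canonical bundles of $\tY(\l,\mu)$ and $\tY(\mu,\l)$ agree on $\Gamma$. So both define the same $\delta_j$. The right adjoint of $\tilde\sT^p$ is then $\mathcal Hom(\tilde\sT^p,\O(\sum\delta_jZ_j))$, which gives (v).

Let $\delta'_j$ be the discrepancies over the variety of paths $(B',A,B)$. With $A$ fixed, the canonical bundles of the two path varieties differ by $\sE(B,C)^h\sE(A,B')^{-h}\simeq\sL^h$. So $\delta_j-\delta'_{r-j}-hj$ is constant, which gives (iv). It also gives
$$\delta_1\equiv\delta_1'+h\equiv h(\l,\mu)+1+h\equiv\e_\l+\e_\mu+1$$
by (\ref{eq:par}). For $\mu=\l^*$ the dominant slice has $F=\Gr_\l$ and $h_F=h$, so $a_\l\in\Z$.
\end{proof}

\section{Properties of the functors}\label{sec:rel}

In this section we prove Theorem \ref{thm:rel}. In each relation both sides will turn out to be shifted sheaves, so it is enough to compare them as equivariant Fourier--Mukai kernels.

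\subsection{Vanishing at a vertex}
Let $m$ be $2$ or $3$, and take indices modulo $m$. Let $S$ be the smooth variety of configurations
$$B\xrightarrow{\nu_i}A_i\xrightarrow{\nu_{i+1}}B_i\qquad(1\le i\le m)$$
with $A_1=z^{\nu_1}$. Let $\sT_i$ be the flat pullback to $S$ of the sheaf $\sT^{p_i}$ on quadrilaterals $(A,B,C,B')=(A_i,B,A_{i+1},B_i)$. Let $\pi$ forget $B$.

\begin{Proposition}\label{prop:star}
If $\sum p_i<m+(2-m)h$, then $\pi_*(\sT_1\otimes\dots\otimes\sT_m)\in D^{\le0}$.
\end{Proposition}
\begin{proof}
{\bf Step 1.} We reduce to one fibre. The support of the positive cohomology is projective and stable under the Iwahori subgroup which fixes $o$ and all minuscule $z^\nu$. If it is nonempty, it contains a fixed point. So it is enough to work at a point where $A_i=z^{\nu_i}$ for all $i$.

The fibre of $\pi$ over such a point is $F=F(\nu_1,\dots,\nu_m)$. Indeed, each Iwahori orbit in the fibre contains some $z^\kappa$. Every root takes values in $\{0,\pm1\}$ on the differences of $\kappa,\nu_1,\dots,\nu_m$, so these points lie in a common closed alcove. The Weyl group of $M$ is transitive on the alcoves whose closure contains all the $\nu_i$, so it moves $\kappa$ to $0$. Thus the fibre is the orbit of $o$ under the parahoric fixing the $A_i$. This orbit is $M/P$.

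{\bf Step 2.} We linearize along $F$. Put $F_i=F(\nu_i,\nu_{i+1})$ and $\n_i=\n(\nu_i,\nu_{i+1})$. The sum $\mathfrak u$ of the $\n_i$ is abelian, since any two of them lie in a common $\n(\nu_j)$. The conormal bundle of $F$ in $\prod F_i$ is $\sN=M\times^PN$, where $N$ consists of those $(\xi_i)\in\bigoplus\n_i$ whose sum has no component in $\n(\nu_1,\dots,\nu_m)$.

The map $(v_i)\mapsto(\operatorname{pr}_{\n_i}(v_{i+1}-v_i))$ identifies $N$ with the cokernel of $\operatorname{Lie}G\to\bigoplus\n(\nu_i)$. Split this map root by root, with $v_i\in\mathfrak u$, by a rule depending only on the numbers $(\alpha,\nu_j)$. We get a family of configurations over $\sN$,
$$B=g\,o,\qquad A_i=g\exp(v_i)z^{\nu_i},$$
and we may arrange that $v_1=0$. The cokernel above is the normal space to the orbit of $(o;z^{\nu_1},\dots,z^{\nu_m})$. So along $F$ this family is transverse to the orbit.

Let $v_i'\in\mathfrak u$ agree with $v_i$ on $\n(\nu_i)$ and with $v_{i+1}$ on the other root spaces. Then $(A_i,B,A_{i+1})$ is the translate by $g\exp(v_i')g^{-1}$ of the point $(g,\xi_i,0)$ of the slice (\ref{eq:slice}). Use the same translation for $B_i$, and put $W=\prod F'_i$. By Proposition \ref{prop:quad}(iii), the restriction of $\bigotimes\sT_i$ to the family is obtained by pulling $\boxtimes_i\sK^{\theta_i}|_{s=0}$ back to $\sN\times T^*W$ and pushing forward to $\sN\times W$. Call this complex $\mathcal F$.

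By transversality, the completion of $S$ along the fibre is the product of a completion of $\sN\times\prod\Gr_{\nu_{i+1}}$ with a formal disc of group directions. By equivariance our complex is constant along the disc. The moment maps of the $T^*F_i$ give a proper map from $\sN$ to a vector space, with zero fibre $F$. Apply the theorem on formal functions to this map and to $\pi$. It shows that we only need the pushforward of $\mathcal F$ to $W$ to lie in $D^{\le0}$.

{\bf Step 3.} We compute this pushforward, as in Laumon's formula for filtered direct images (see \cite{CDK}). The resolutions $\hat X_i$ of $F_i\times F_i'$ are locally trivial over $F_i$. So the preimage $\hat X$ of $F$ in $\prod\hat X_i$ is smooth, with a normal crossing boundary $E$. There is an exact sequence
$$0\to\sN\to\bigoplus_i\Omega^1_{\hat X_i}(\log)|_{\hat X}\to\Omega^1_{\hat X}(\log E)\to0.$$
We are pushing forward the Koszul complex of the section $\xi+\xi'$ of the middle term, where $\xi\in\sN$ and $\xi'\in T^*W$. Since $\xi$ runs over a subbundle, pushing forward along $\sN$ leaves the Koszul complex of $\xi'$ in the quotient. Its term in degree $i-\dim\hat X$ is
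\begin{equation}\label{eq:terms}
\Omega^i_{\hat X}(\log E)\otimes\O\Big(\sum_j\lfloor\theta_j\rho^*H_j\rfloor\Big)\otimes\O_F(h_F)\otimes\omega_W^{-1}\otimes\O_{T^*W}.
\end{equation}
Adding the fractional parts to the line bundle here gives $\O_F(h_F+\sum\theta_j)$, modulo pullbacks from $W$. We have $\sum h_{F_j}=2h_F+(m-2)h$, by (\ref{eq:ind}) if $m=3$ and trivially if $m=2$. Take each $\theta_j$ just below $\frac12(1-p_j-h_{F_j})$. The hypothesis then gives $h_F+\sum\theta_j>0$. After subtracting a small exceptional divisor, Theorem \ref{thm:EV} applies to $\hat X\to W$ and gives the claim.
\end{proof}

\subsection{Invertibility and the braid relation}
\begin{proof}[Proof of Theorem \ref{thm:rel}(i) and (ii)]
Let $\sK$ be either side of (ii), formed with the deformed kernels over $\bA^3$. For the left side, the paths involved are
$$(L_0,L_1,L_{12},L_{123}),\ (L_0,L_2,L_{12},L_{123}),\ (L_0,L_2,L_{23},L_{123}),\ (L_0,L_3,L_{23},L_{123}).$$
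Only $B=L_2$ is integrated out, and its neighbours are $L_0,L_{12},L_{23}$. The outer kernels are flat pullbacks from quadrilaterals. So the tensor products may be taken over the varieties of paths $(L_0,L_2,L_{12})$ and $(L_0,L_2,L_{23})$. Hence the derived restriction of $\sK$ to $0\in\bA^3$ is computed by the pushforward in Proposition \ref{prop:star}, with the middle kernel rotated. By Proposition \ref{prop:quad}(iv), the exponents add up to
$$(\e_{\l_1}-\e_{\l_2}+1)+(\e_{\l_2}-\e_{\l_3}+1)-h-(\e_{\l_1}-\e_{\l_3}+1)=1-h.$$
The right side is treated in the same way.

So the restriction lies in $D^{\le0}$. By Nakayama's lemma and loop rotation, so does $\sK$. The same holds for its right adjoint, whose exponents add up to $-1-h$ by Proposition \ref{prop:quad}(v). This adjoint is $\sK^\vee[\dim Y]$ up to a line bundle. Convolution morphisms are semismall, so the support of $\sK$ has dimension at most $\dim Y$ over each point of $\bA^3$. By Lemma \ref{lem:CM}, $\sK$ is a Cohen--Macaulay sheaf of dimension $\dim Y+3$, and it is flat over $\bA^3$.

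Thus $\sK$ is determined by its restriction to the complement of $x_1=x_2=x_3$. Near a point where only $x_i=x_j$, two of the three kernels are graphs of the factorization isomorphisms. There $\sK$ is the product of the deformed crossing of strands $i,j$ with the identity of the third strand, as an extension of the structure sheaf of the generic graph. This description is the same for both sides, which proves (ii).

For (i), apply the same argument to $\tilde\sT^{-p}\circ\tilde\sT^p$, with $m=2$. We get a Cohen--Macaulay sheaf which is $\O_\Delta$ over $x_1\ne x_2$. So it is a line bundle on the diagonal, equal to $\O_\Delta$ times a power of $x_1-x_2$. The power is zero because $Z_0$ has coefficient zero in both kernels.
\end{proof}

\subsection{Cups and caps}
\begin{proof}[Proof of Theorem \ref{thm:rel}(iii)--(v)]
The loci $L_0=L_2$ and $L_1=L_3$ in $Y(\l,\l^*,\l)$ meet transversely in a copy of $\Gr_\l$. The line bundles of the cup and cap cancel there, which gives (iii).

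For (iv), start from a path $(B',A,B)$. Add $\cu_\mu$ on the right, apply $\sT^p_{\l\mu}$ in the middle, and close with $\ca_{\mu^*}$ on the left. The first two operations give the flat pullback of $\sT^p$ to the space of quadrilaterals with an extra neighbour $B'$ of $A$. The cap restricts this to the section where $B'$ is the fourth vertex. The result is
$$\sT^p\otimes\sE(B,C)^{a_\mu}\otimes\sE(B',A)^{a_\mu}\simeq\sT^p\otimes\sL^{a_\mu}=\sT^{p+2a_\mu}.$$
For $p=\e_\l-\e_\mu\pm1$, the rotated exponent is $-h-p-2a_\mu=\e_{\mu^*}-\e_\l\mp1$, as required.

In (v) we have $F=\Gr_\l$, and the slices $T^*F$ and $T^*F'$ are open in the two convolution varieties. Take $\theta=a_{\l^*}\mp\varepsilon$ with $\varepsilon>0$ small. The calculation of Step 3, with $m=1$ and $\sN$ the zero section, gives the complex (\ref{eq:terms}) tensored with $\O_F(a_\l)$. The line bundles from $F$ cancel, since $h+a_\l+a_{\l^*}=0$.

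Now $T^*F'$ is a subbundle of $\Omega^1_{\hat X}(\log E)$. So the cohomology sheaves of this complex lie on the zero section. In degree $i-d_\l$ we get $\Omega^i_{\hat X/F'}(\log E)\otimes\O_{F'}(a_{\l^*})$, further tensored with $\O(-E)$ for the upper sign. By the degeneration of the logarithmic Hodge--de Rham spectral sequence \cite{De}, their direct images compute the cohomology of the fibres of $U\to F'$, with compact supports for the upper sign. These fibres are affine spaces. So only $\O_{F'}(a_{\l^*})[\mp d_\l]$ survives.
\end{proof}

\section{The map on the Grothendieck group}\label{sec:K}

\subsection{Limits of localized matrices}
Let $T_0$ be the $\sigma$-fixed subtorus of the maximal torus of the simply connected cover of $G$. In this section characters are evaluated on $\sigma T_0\times\C^\times$. Since $\sigma$ acts trivially on the root spaces which it preserves, $\Lambda(V)$ has one factor $1-v$ for each $\sigma$-orbit of roots in $V$, where $v$ is the product over the orbit.

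The fixed points are the $y=(\mu_1,\dots,\mu_n)$ with $\mu_i$ a weight of $V_{\l_i}$. They index the standard basis of the tensor product, where in each factor all nonzero entries of $E_i$ and $F_i$ are $1$. A class $\mathcal F$ has coordinates $[\mathcal F]_y/\Lambda(T_y^*Y)$. By localization, kernels act on these coordinates by matrices.

For a tangent weight $v$, let $|v|$ be $v$ or $v^{-1}$ according as its root is positive or negative. Put
$$g_\pm(y)=\prod_i\sE(L_{i-1},L_i)_y^{-\e_{\l_i}/2}\prod_{v\in T_yY}|v|^{\pm1/4},\qquad c^\pm_y(\mathcal F)=\frac{g_\pm(y)[\mathcal F]_y}{\Lambda(T_y^*Y)} .$$
Fix a sufficiently divisible regular dominant cocharacter $\eta$ of $T_0$.

\begin{Proposition}\label{prop:lim}
The matrices of cups, caps and positive crossings have limits along $\pm\eta$ in the coordinates $c^\pm$. The limits along $\eta$ do not depend on the other strands. For cups and caps their nonzero entries are units of $\sR$. For $\T^+$ the limit is a power of $q$ times $\mathrm{Flip}\circ R$, where
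$$R=q^{(\cdot,\cdot)}\Big(1+\sum_i(q_i-q_i^{-1})E_i\otimes F_i+\cdots\Big).$$
Here $q_i=q^{(\alpha_i,\alpha_i)/2}$, and the omitted terms raise the first weight by a sum of at least two simple roots of $\g$.
\end{Proposition}
\begin{proof}
Strands on the right do not affect the matrices. Strands on the left multiply the torus variables by powers of $q$, which will not affect the limits.

Let $F=\Gr_\l$. At a point $y=(\mu,-\mu)$ we have $T_yY=T_yF+t^{-1}T^*_yF$. Up to constants, the entries of the cup and cap are
$$\frac{\omega_{F,y}^{1/2}}{\Lambda(T_y^*F)}\prod_{v\in T_yF}|qv|^{\pm1/2}\quad\text{and}\quad\omega_{F,y}^{1/2}\,\Lambda(tT_yF)\prod_{v\in T_yF}|qv|^{\mp1/2}.$$
Both tend to units.

Now consider the entry of $\T^+$ from $y=(\mu_1,\mu_2)$ to $y'=(\mu_2',\mu_1')$. It vanishes unless the total weights agree. Use the slice through $y$. Its rank is $r=(\l,\mu)-(\mu_1,\mu_2)$, and $u=(y,y')$ is a point of $X=F\times F'$ with $\O(H)_u=e^{\mu_1-\mu_1'}$. Put $b=\e_\l-\e_\mu$ and $\theta=-\frac12(b+h_F)-\varepsilon$. By Proposition \ref{prop:quad}(iii) and (\ref{eq:chi}), the entry before rescaling by $g_\pm$ is
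$$q^{-r}\,\sL_u^{b/2}\,\phi_u\cdot q^{\dim F}\omega_{X,u}^{-1/2}\frac{\Lambda(T_y^*F)}{\Lambda(tT_{y'}F')},\qquad\phi_u=e^{\varepsilon(\mu_1'-\mu_1)}\chi_u^\theta .$$
Along $\eta$, the part after the dot has leading term
$$\pm\prod_{v\in T_yF}|v|^{1/2}\prod_{v\in T_{y'}F'}|tv|^{-1/2}.$$
The sign counts the $\sigma$-orbits of negative roots in $T_yF$ and of positive roots in $T_{y'}F'$.

The space $T_yY$ is the sum of $T_yF+t^{-1}T_y^*F$ and the tangent space to the orbit of $z^{\mu_1+\mu_2}$. The same holds at $y'$. So by Proposition \ref{prop:quad}(ii), up to a fixed power of $q$,
$$g_+(y)/g_+(y')=\sL_u^{b/2}\prod_{v\in T_yF}|qv|^{1/2}\prod_{v\in T_{y'}F'}|qv|^{-1/2}.$$
The rescaled entry is therefore $\pm q^{-r-\ell}\phi_u(1+o(1))$, where $2\ell$ is the number of positive roots in $T_uX$ minus the number of negative ones.

The function $\phi_u$ is independent of $\varepsilon$. Letting $\varepsilon\to0$ in Lemma \ref{lem:limit} shows that it is bounded along every cocharacter. This gives the limit along $\eta$, and the same calculation works along $-\eta$. Write $\phi_u$ over a product of factors $1-e^{-\alpha}$ with $\alpha>0$. By boundedness, its numerator has exponents in the negative cone. So the limit is the constant term of the numerator. It is the same for all regular dominant $\eta$, and may be computed by first going along a wall.

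If $(\mu_1'-\mu_1,\eta)<0$ for some regular dominant $\eta$, the limit is $0$, since $\chi_u^\theta$ is bounded. If $\mu_1'=\mu_1$, then $u\in U$ and $T_{y'}F'=T_y^*F$. So $\phi_u\to1$ and the entry tends to $q^{-r}$.

Finally let $\mu_1'=\mu_1+\alpha_i$, and go along the wall of $\alpha_i$. The fixed component is $\p^1\times\p^1$, or a product of two copies exchanged by $\sigma$. It contains the point $(P,P^-)$, so $n_+=n_-$. With $v=e^{\alpha_i}$, Lemma \ref{lem:limit} gives
$$\phi_u\to\frac{(q_i-q_i^{-1}v)(q_i-q_i^{-1})v}{(1-v)^2}\to-q_i^{-1}(q_i-q_i^{-1}).$$
The roots of $T_{y'}F'$ are obtained from those of $T_yF$ by applying $-s_i$. So the sign is $-1$ and $q^{-\ell}=q_i$. The entry tends to $q^{-r}(q_i-q_i^{-1})$.
\end{proof}

\begin{Lemma}\label{lem:R}
The map $\mathrm{Flip}\circ R$ is the braiding of $U_q(\g)$. The limits of cups and caps are unit multiples of coevaluations and evaluations.
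\end{Lemma}
\begin{proof}
By Theorem \ref{thm:rel}(ii), $R$ satisfies the Yang--Baxter equation. Take the coefficient of $R_{13}R_{23}$ which lowers a weight of the third factor by $\alpha_i$. It is $\Delta(E_i)=E_i\otimes K_i+1\otimes E_i$ times a nonzero function of the total weight. Likewise $R_{13}R_{12}$ gives $\Delta(F_i)=F_i\otimes1+K_i^{-1}\otimes F_i$. So $\mathrm{Flip}\circ R$ is a map of $U_q(\g)$-modules. It agrees with the braiding on the tensor product of a highest and a lowest weight vector, which generates.

By Theorem \ref{thm:rel}, a strand can be pulled across both legs of a cup. Taking the same coefficient shows that every $\Delta(E_i)$ kills the limit of the cup. This limit has weight zero, so it is invariant. Caps are determined by the zigzag relation.
\end{proof}

\subsection{An integral basis}
We return from the limit to $K(Y)$ by an interpolation like the one defining stable envelopes \cite{Ok}.

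\begin{Proposition}\label{prop:basis}
The modules $K(Y(\ul))$ have $\sR$-bases in which cups, caps and positive crossings act by their limits along $\eta$.
\end{Proposition}
\begin{proof}
Let $K_\eta$ be defined like $K(Y)$, with additional equivariance for $\eta$. It is free over $\sR[a^{\pm1}]$ on the structure sheaves of the closures of the $\sigma$-stable Bia\l ynicki-Birula cells. Setting $a=1$ gives $K(Y)$.

Put $\bar c_y=c_y^-\prod_{v\in T_yY}v^{-1/2}$. The exponent of $a$ in this extra factor is $-\frac h2(\sum\mu_i,\eta)$, which depends only on the total weight. So the matrices are still bounded at $a=0$ in the coordinates $\bar c$. Hence they preserve
$$\mathcal H=\{\mathcal F\in K_\eta:\ c_y^+(\mathcal F)\in\sR[[a^{-1}]]\text{ and }\bar c_y(\mathcal F)\in\sR[[a]]\text{ for all }y\}.$$

Take the cell at $y$ which is tangent to the positive weights. Let $b_y$ be the class of its closure divided by $g_+(y)$. The coordinates of the $b_y$ form a triangular matrix. The diagonal entry $c_y^+(b_y)$ tends to $1$ as $a\to\infty$. At $a=0$ the leading term of $\bar c_y(b_y)$ is
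$$\pm\prod_{v>0}v\cdot\prod_v|v|^{-1/2}\cdot\prod_vv^{-1/2}=\pm1.$$

Given $f_\infty\in\sR((a^{-1}))$ and $f_0\in\sR((a))$, there is a Laurent polynomial $f$ with $f_\infty-f\in a^{-1}\sR[[a^{-1}]]$ and $f_0-f\in\sR[[a]]$. So we can subtract multiples of lower $b_{y'}$ from $b_y$, one at a time, to get $s_y\in\mathcal H$ with $c^+_{y'}(s_y)\to\delta_{yy'}$.

The $s_y$ form a basis of $K_\eta$. They also span $\mathcal H$ over $\sR$: the top coefficient of an element of $\mathcal H$ is a Laurent polynomial bounded at $0$ and $\infty$, so it is constant. Thus the matrices in this basis are independent of $a$, and they equal their limits. Now set $a=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Use the bases of Proposition \ref{prop:basis} and apply Lemma \ref{lem:R}. Twist $\T^+$ so that it induces the braiding, and twist $\T^-$ so that it remains the inverse. For a downward strand labelled $\l$, identify $V_{\l^*}$ with $V_\l^*$ so that one of the two oriented cups is the coevaluation. Twist the caps so that the zigzag relations are exact.

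The other oriented cup is then correct up to a unit $\pm q^k$, which we remove by twisting that cup and its cap. If $\sigma\ne1$ every unit comes from a twist. If $\sigma=1$ the sign is $+$, because the circle $H^*(\Gr_\l)[d_\l]$ has sign $(-1)^{d_\l}$, as does its value under $\psi$. This proves (ii).

By Theorem \ref{thm:rel}, every defining relation of framed oriented tangles holds up to twist. In particular left and right curls of the same sign give the same shift. By (ii), the two sides of a relation induce the same nonzero map of free $\sR$-modules, so the twist is trivial. This proves (i). Part (iii) was proved in section \ref{sec:cob}.
\end{proof}

\end{document}
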